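# Inverse Spectral Method for Rectangular Matrix Nonlinear Schrödinger Equation without Boundary Conditions

Claude

*Autonomous unpublished manuscript*

## Abstract

The rectangular matrix nonlinear Schrödinger equation, self-focusing or self-defocusing, is solved for all times and all initial data in the modulation space $M^{\infty,1}(\mathbb R)$, with no condition at spatial infinity. The solution is given by one linear $\bar\partial$-equation whose coefficient is the initial datum itself. In the self-focusing case the amplitude grows at most linearly in time, and a smooth datum built from multi-solitons attains this rate.

## 1. Introduction

The nonlinear Schrödinger (NLS) equation was integrated by Zakharov and Shabat [1], and their inverse scattering method was extended to vector [2] and matrix [3] fields. Ieda, Uchiyama and Wadati [4] treated square matrix fields whose limits at $x\to\pm\infty$ satisfy $Q_\pm^\dagger Q_\pm=\lambda_0^2I$. They left open both the rectangular case and the rigorous justification of the method. Later work developed the square case [5] and several vector cases [6–9], each for a prescribed background.

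Without a prescribed background there are no scattering data in the usual sense, and the conserved integrals diverge. Even global existence was long open [10]. It has recently been proved for the scalar equation in the following settings.

- Kotani, Wang, Xu and Zhang [11] constructed global solutions, for both signs, from data with five bounded derivatives. They proved well-posedness in the five-derivative modulation space $M^{\infty,1}_5$. Their bounds come from compactness and give no rate of growth.
- Klaus [12] proved global well-posedness in $M^{\infty,1}$ itself for the self-defocusing sign. He noted that his argument does not reach the self-focusing sign.
- Athanassoulis [13] treated the self-focusing sign in the Zhidkov space.

In this paper we prove global well-posedness in $M^{\infty,1}$ for both signs and every matrix size. We also give an exact solution formula and determine the optimal rate of growth in the self-focusing case. To our knowledge the self-focusing theorem, the formula and the optimal rate are new even for the scalar equation.

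Several ideas are borrowed. Weyl functions near the real axis are central in [11], and their rectangular version is developed in [14]. Our spectral datum is essentially the diagonal Green's function used in [15]. Modulation norms are controlled by summing over real spectral shifts in [12, 16]. The $\bar\partial$ method and the use of nonanalytic extensions go back to [17, 18]. The new step is to transport each eigenfunction along a line moving with its own group velocity, and then to apply maximum principles in the spectral plane.

Section 2 states the results and introduces the Lax pair. Section 3 treats in turn the direct problem, the inverse problem, the time dependence and the soliton solutions. Section 4 lists what remains open.

## 2. Formulation

We consider
$$
iQ_t+Q_{xx}-2\varepsilon QQ^\dagger Q=O,\qquad Q(x,0)=Q_0(x), \tag{2.1}
$$
for an $m\times l$ matrix $Q$. The sign $\varepsilon=-1$ is self-focusing and $\varepsilon=+1$ is self-defocusing.

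We write $|\cdot|$ for the Euclidean or operator norm and $\|\cdot\|$ for its supremum over $x$. We put $\operatorname{Re}X=(X+X^\dagger)/2$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. The spectral parameter is $\lambda=\xi+i\eta$, and $\bar\partial=(\partial_\xi+i\partial_\eta)/2$. Constants $C$ are absolute, and in particular independent of $m$ and $l$, unless stated otherwise.

### 2.1 Nondecaying initial data

For bounded continuous $Q(x)$ and $\eta>0$, put
$$
\widehat Q(x,\lambda)=\int_{\mathbb R}e^{2i\xi s-2\eta|s|}Q(x+s)\,ds,\qquad
N_\eta(Q)=\frac1\pi\int_{\mathbb R}\|\widehat Q(\cdot,\xi+i\eta)\|\,d\xi .
$$
The functions with $N_1<\infty$ form the modulation space $\mathcal X=M^{\infty,1}(\mathbb R)$ [19]. The norm $N_\eta$ is comparable to the sum of the supremum norms of the pieces of $Q$ in a smooth partition into frequency intervals of length $\eta$. By scaling, the comparison is uniform in $\eta$.

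The space $\mathcal X$ contains $C_b^2$, all bounded functions with derivative in $L^2$, and all absolutely convergent sums of plane waves. Here $C_b^k$ means that the derivatives up to order $k$ are bounded and continuous. Thus backgrounds of any rank, smooth steps and smooth quasiperiodic fields are all admitted.

Fourier inversion gives
$$
Q(x+s)=\frac{e^{2\eta|s|}}\pi\int e^{-2i\zeta s}\,\widehat Q(x,\zeta+i\eta)\,d\zeta . \tag{2.2}
$$
For $\eta\le\eta'$ we have
$$
\|Q\|\le N_{\eta'}\le N_\eta\le C(\eta'/\eta)N_{\eta'} . \tag{2.3}
$$
The first inequality is (2.2) at $s=0$. The second holds because $\widehat Q$ at height $\eta'$ is the Poisson integral of $\widehat Q$ at height $\eta$. The third follows by counting frequency intervals.

We measure the size of $Q$ by
$$
\kappa(Q)=\inf\{\eta>0:\ N_\eta(Q)\le\eta\}.
$$
By (2.3), $N_\eta\le\kappa$ for $\eta>\kappa$, and
$$
\|Q\|\le\kappa\le\max(1,N_1),\qquad N_1\le C\kappa(1+\kappa). \tag{2.4}
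$$
The symmetry $Q\mapsto aQ(ax,a^2t)$ of (2.1) multiplies $\kappa$ by $a$.

We use the block matrices
$$
\sigma=\begin{pmatrix}I_m&O\\O&-I_l\end{pmatrix},\qquad
\mathcal Q=\begin{pmatrix}O&Q\\ \varepsilon Q^\dagger&O\end{pmatrix},\qquad
J=\begin{pmatrix}I_m&O\\O&-\varepsilon I_l\end{pmatrix}.
$$
"Diagonal" and "off-diagonal" refer to these blocks. A subscript $0$ on a field means $t=0$.

**Theorem 1.** *For every $Q_0\in\mathcal X$, equation (2.1) has a unique solution $Q\in C(\mathbb R;\mathcal X)$ in the Duhamel sense. On bounded time intervals the solution map is Lipschitz on bounded sets. With $\kappa_0=\kappa(Q_0)$,*
$$
\|Q(t)\|\le\kappa(Q(t))\le
\begin{cases}C\kappa_0\,(1+\kappa_0^2|t|),&\varepsilon=-1,\\[2pt] C\kappa_0\exp(C\kappa_0^2|t|),&\varepsilon=+1.\end{cases}
$$
*If $\varepsilon=+1$ and $Q_0\in C_b^k$ with $k\ge2$, then $\kappa(Q(t))=O(|t|^{1/(k-1)})$ as $|t|\to\infty$.*

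**Theorem 2.** *Let $Q_0\in\mathcal X$. For each $(x,t)$ there is exactly one bounded continuous matrix function $\mu$ on $\mathbb C$ such that*
$$
\bar\partial\mu=-2t\,\mu\,e^{4it|\lambda|^2\sigma}\mathcal Q_0(x+4t\xi) \tag{2.5}
$$
*in the sense of distributions and $\mu(i\eta)\to I$ as $\eta\to+\infty$. The solution of (2.1) is*
$$
Q(x,t)=\lim_{\eta\to+\infty}\left[e^{4it\eta^2}Q_0(x)-2\eta\,\mu_{12}(i\eta)\right]. \tag{2.6}
$$

**Theorem 3.** *For $\varepsilon=-1$ there is $Q_0\in C_b^\infty$ whose solution satisfies $\|Q(t)\|\ge2t$ for all $t\ge1$.*

For $C_b^\infty$ data, therefore, the largest possible self-focusing growth is exactly linear, whereas self-defocusing growth is slower than every positive power of $t$.

We take the standard local theory as known; see [20] and [12, Sec. 2]. It uses only the product estimate in $\mathcal X$ and the strong continuity of $e^{it\partial_x^2}$, so it applies to matrices and to both signs. It gives three facts.

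- There is a unique local solution, which continues as long as $N_1$ stays bounded.
- Solutions with a common bound on $N_1$ depend Lipschitz continuously on their data.
- Data in $C_b^\infty$ give *smooth solutions*, meaning that all derivatives are bounded on compact time intervals of the lifespan.

Mollification converges in $\mathcal X$ and increases neither $N_\eta$ nor the $C_b^k$ norms. We therefore work with nonzero smooth solutions and pass to the limit afterwards. We take $t>0$, since $\overline{Q}(x,-t)$ also solves (2.1).

### 2.2 Lax pair

Equation (2.1) is the compatibility condition of $\psi_x=U\psi$, $\psi_t=V\psi$, where
$$
U=-i\lambda\sigma+\mathcal Q,\qquad V=-2i\lambda^2\sigma+2\lambda\mathcal Q+i\sigma(\mathcal Q_x-\mathcal Q^2).
$$
Let $\Phi(x,t,\lambda)$ be the fundamental solution with $\Phi(0,0,\lambda)=I$. It is entire in $\lambda$, of order at most two. For fixed $(x,t)$ define
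$$
T(y,\lambda)=\Phi(x,t,\lambda)\Phi(y,0,\lambda)^{-1},\qquad M(\lambda)=T(x+4t\xi,\lambda).
$$
Thus $M$ transports solutions from $(x+4t\xi,0)$ to $(x,t)$. Since $T$ is entire and $T_y=-TU_0$,
$$
\bar\partial M=-2t\,M\,U_0(x+4t\xi,\lambda). \tag{2.7}
$$
It follows that $\mu=Me^{-2it|\lambda|^2\sigma}$ satisfies (2.5).

### 2.3 Balance laws

Write $X^\sharp=JX^\dagger J$. Then $U(\bar\lambda)^\sharp=-U(\lambda)$, and the same holds for $V$. Hence
$$
T(y,\bar\lambda)^\sharp=T(y,\lambda)^{-1},\qquad M(\bar\lambda)^\sharp=M(\lambda)^{-1}. \tag{2.8}
$$
Moreover $U+U^\sharp=2\eta\sigma$ and $V+V^\sharp=8\xi\eta\sigma+4i\eta\mathcal Q$. For a vector solution, the quantity $[\psi]=\psi^\dagger J\psi$ therefore obeys
$$
\partial_x[\psi]=2\eta\,\psi^\dagger J\sigma\psi,\qquad
(\partial_t-4\xi\partial_x)[\psi]=4i\eta\,\psi^\dagger J\mathcal Q\psi . \tag{2.9}
$$

## 3. Inverse Spectral Method

### 3.1 Direct problem

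Let $E_\pm$ be the spaces of solutions of $\psi_x=U\psi$ that tend to zero as $x\to\pm\infty$. When they are complementary, let $S(x,\lambda)$ be the matrix that acts as $+1$ on the values of $E_-$ at $x$ and as $-1$ on those of $E_+$. This is our spectral datum. It satisfies $S^2=I$ and $S_x=[U,S]$.

For fixed $\lambda$ the matrices $M^{\pm1}$ are bounded in $x$, because $V-4\xi U$ is bounded. The time evolution therefore preserves $E_\pm$, and
$$
S(x,t,\lambda)=M(\lambda)\,S_0(x+4t\xi,\lambda)\,M(\lambda)^{-1} \tag{3.1}
$$
wherever $S_0$ exists.

**Lemma 1.** *Consider $\psi_x=(D+W)\psi$ with bounded continuous coefficients, $D$ diagonal and $W$ off-diagonal. Suppose that $\operatorname{Re}(\sigma D)\ge\alpha>0$ and $\|W\|\le\alpha/2$. Then*
$$
\Gamma_x=[D,\Gamma]+W-\Gamma W\Gamma \tag{3.2}
$$
*has an off-diagonal solution with $\|\Gamma\|\le\|W\|/\alpha$. The two block columns of $I+\Gamma$ span $E_-$ and $E_+$, and*
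$$
|S|\le3,\qquad |S-\sigma|\le4\|W\|/\alpha,\qquad S=\sigma+2\gamma\sigma+O(\|\gamma\|^2).
$$
*Here $\gamma$ is the bounded off-diagonal solution of $\gamma_x=[D,\gamma]+W$, and $\|\Gamma-\gamma\|\le\|\gamma\|^2$.*

*Proof.* On bounded off-diagonal functions, $\partial_x-[D,\cdot\,]$ has an inverse of norm at most $1/(2\alpha)$. It is obtained by integrating the lower block from $-\infty$ and the upper block from $+\infty$. Thus (3.2) is a fixed point equation for a contraction of the ball $\|\Gamma\|\le1/2$. The fixed point satisfies $\|\Gamma\|\le\|W\|/\alpha$ and $\|\Gamma-\gamma\|\le\|\Gamma\|^2/4$, whence $\|\Gamma\|\le2\|\gamma\|$.

The substitution $\psi=(I+\Gamma)\phi$ gives the diagonal system $\phi_x=(D+W\Gamma)\phi$. As $x$ increases, its first block grows exponentially and its second block decays exponentially. This identifies $E_\pm$, and so
$$
S=(I+\Gamma)\sigma(I+\Gamma)^{-1}=\sigma+2\Gamma\sigma(I+\Gamma)^{-1}.
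$$
The estimates follow. ∎

The fixed point inherits continuous or holomorphic dependence on a parameter. For $U$ itself the lemma applies when $\eta\ge2\|Q\|$, with $\alpha=\eta$ and
$$
\gamma_{12}=-\int_0^\infty e^{2i\lambda s}Q(x+s)\,ds,\qquad
\gamma_{21}=\varepsilon\int_0^\infty e^{2i\lambda s}Q^\dagger(x-s)\,ds. \tag{3.3}
$$
For the initial datum we must go much closer to the real axis.

**Lemma 2.** *There are constants $K\ge1$ and $0<\nu\le1/4$ with the following property. If $N_1(Q_0)\le\nu$, there is a continuous function $c(\xi)>0$ with*
$$
Kc\le\tfrac14,\qquad\int c\,d\xi\le1,\qquad c(\xi)\le Cc(\xi')\quad(|\xi-\xi'|\le1),
$$
*and a matrix $A(y,\lambda)$, of class $C^1$ and holomorphic in $|\eta|<2$, such that:*

*(a) $A^2=I$, $|A-\sigma|\le1/8$ and $|A_y-[U_0,A]|\le Cc(\xi)$. For real $\lambda$, $A^\sharp=A$.*

*(b) $S_0$ exists, is continuous and satisfies $|S_0|\le3$ on $\{\eta\ge Kc(\xi)\}$. It is holomorphic in the interior. For $Kc\le\eta\le1$ we have $|S_0-A|\le Kc/(8\eta)$.*

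*(c) For $0\le\eta\le1$, solutions of $\psi_y=U_0\psi$ satisfy $|\psi(y')|\le2e^{(2\eta+Kc)|y'-y|}|\psi(y)|$.*

*If instead $\|Q_0\|_{C_b^k}\le\nu$ with $k\ge2$, the same holds with $c=\nu\langle\xi\rangle^{-k}$. All constants then depend on $k$.*

*Proof.* Put $p(\zeta)=\pi^{-1}\|\widehat Q_0(\cdot,\zeta+i)\|$ and define
$$
b=p*\langle\cdot\rangle^{-1},\qquad c=p*\langle\cdot\rangle^{-2}.
$$
Then $b,c\le\nu$ and $\int c\le\pi\nu$, and $c$ varies by a bounded factor on unit intervals. The Cauchy–Schwarz inequality gives $b^2\le\nu c$.

Fix a real smooth function $\chi$, supported in $[-1,1]$ and equal to one near $0$. Define
$$
Y=-\frac12\int\operatorname{sgn}(s)\chi(s)e^{2i\lambda s\sigma}\mathcal Q_0(y+s)\,ds,\qquad
R=\frac12\int\operatorname{sgn}(s)\chi'(s)e^{2i\lambda s\sigma}\mathcal Q_0(y+s)\,ds .
$$
Both are entire in $\lambda$. Integration by parts gives $Y_y+i\lambda[\sigma,Y]=\mathcal Q_0+R$.

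Insert (2.2) at height $1$ into these integrals. For $|\eta|<2$, the $s$-integral in $Y$ becomes the Fourier transform of a compactly supported function of bounded variation. The one in $R$ becomes the Fourier transform of a test function. Hence $|Y|\le Cb(\xi)$ and $|R|\le Cc(\xi)$.

Set $G=e^Y$. The substitution $\psi=G\tilde\psi$ replaces $U_0$ by
$$
\begin{aligned}
\tilde U&=-i\lambda\sigma+e^{-Y}\mathcal Q_0e^{Y}-\int_0^1e^{-\tau Y}(\mathcal Q_0+R)e^{\tau Y}d\tau\\
&=-i\lambda\sigma-\tfrac12[Y,\mathcal Q_0]+O(b^2+c).
\end{aligned}\tag{3.4}
$$
The commutator is diagonal. Thus $\tilde U=-i\lambda\sigma+\Lambda+W$, where $\Lambda$ is diagonal, $W$ is off-diagonal, $|\Lambda|\le C\nu$ and $|W|\le C_1c$ with $C_1\ge1$.

For real $\lambda$ we have $Y^\sharp=-Y$. Hence $G^\sharp=G^{-1}$ and $\tilde U^\sharp=-\tilde U$, so $\Lambda$ is anti-Hermitian there. Cauchy's estimate for $\partial_\lambda\Lambda$ now gives $|\operatorname{Re}\Lambda|\le C\nu\eta$ for $0\le\eta\le1$.

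Take $K=128C_1$ and $A=G\sigma G^{-1}$. Choose $\nu$ so small that $Kc\le1/4$, $\int c\le1$, $|\operatorname{Re}\Lambda|\le\eta/2$, $|G^{\pm1}|\le\sqrt2$ and $|A-\sigma|\le1/8$.

Then (a) follows from $A_y-[U_0,A]=-G[W,\sigma]G^{-1}$. For (b), apply Lemma 1 to $\tilde U$ with $\alpha=\eta/2$ when $Kc\le\eta\le1$, and to $U_0$ when $\eta\ge1/2$. The two constructions agree because $E_\pm$ are intrinsic. Statement (c) follows from $|\operatorname{Re}\tilde U|\le2\eta+Kc$.

For $C_b^k$ data we iterate, starting from $\Lambda=O$ and $W=\mathcal Q_0$. Suppose that after $j<k$ steps $\Lambda=O(\nu)$ and $W=O(\nu\langle\xi\rangle^{-j})$ in $C_b^{k-j}$. Form $Y$ and $R$ with $W$ in place of $\mathcal Q_0$. One integration by parts shows that both are $O(\nu\langle\xi\rangle^{-j-1})$ in $C_b^{k-j-1}$. As in (3.4), the new coefficient is $-i\lambda\sigma+\Lambda+O(\nu\langle\xi\rangle^{-j-1})$ in that space.

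Each step preserves holomorphy and the symmetry for real $\lambda$. After $k$ steps we conclude as before, with $G$ the product of the $k$ exponentials. ∎

### 3.2 Inverse problem

We first recover the size of $Q$ from $S$.

**Lemma 3.** *Let $Q\in\mathcal X$ and $\rho\ge1$. Suppose that $\int\|S-S^\sharp\|\,d\xi\le\rho$ at every height $\eta\ge\max(1,2\|Q\|)$. Then $\kappa(Q)\le C\rho$.*

*Proof.* By (3.3), $\widehat Q=\varepsilon\gamma_{21}^\dagger-\gamma_{12}$. Lemma 1 therefore gives
$$
(S-S^\sharp)_{12}=2\widehat Q+O(\|\gamma\|^2).
$$
Inserting (2.2) into (3.3) yields
$$
\|\gamma(\xi+2i\eta)\|\le\frac1{2\pi}\int\frac{\|\widehat Q(\cdot,\zeta+i\eta)\|}{|\xi-\zeta+i\eta|}\,d\zeta .
$$
By Minkowski's inequality, $\int\|\gamma(\xi+2i\eta)\|^2d\xi\le N_\eta^2/\eta$. For $\eta\ge\max(1,N_\eta)$ the hypothesis applies at height $2\eta$, and (2.3) gives
$$
N_\eta\le CN_{2\eta}\le C_2(\rho+N_\eta^2/\eta),\qquad C_2\ge1 .
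$$

Let $\eta$ be the least of the numbers $1,2,4,\dots$ with $N_\eta\le\eta/(2C_2)$. Then $\kappa\le\eta$ and $N_\eta\le2C_2\rho$. Either $\eta=1$, or $\eta/(4C_2)<N_{\eta/2}\le CN_\eta$. In both cases $\eta\le C\rho$. ∎

To recover $Q$ itself we need a preliminary bound on $M$.

**Lemma 4.** *If $|Q|\le a$ on $\mathbb R\times[0,t]$ with $a\geq1$, then $|M(\lambda)^{\pm1}|\le C(a,t)$ for all $x$ and $\lambda$.*

*Proof.* Let $\eta\ge2a$ and $\psi\in E_\pm$. By Lemma 1, one block of $\psi$ is at most $a/\eta$ times the other in length. Hence $\frac35|\psi|^2\le|[\psi]|\le|\psi|^2$, and (2.9) gives
$$
|(\partial_t-4\xi\partial_x)[\psi]|\le8a^2|\psi|^2 .
$$
So $|\psi|$ changes by a factor at most $Ce^{Ca^2t}$ along the line of transport. The projections $(I\pm S)/2$ have norm at most $2$, which proves the claim for $\eta\ge2a$. The symmetry (2.8) covers $\eta\le-2a$.

Now fix $\xi_*$ and put $y_*=x+4t\xi_*$. On the lines $|\eta|=2a$ we have $|T(y_*,\lambda)|\le|M(\lambda)|e^{12at|\xi-\xi_*|}$. Thus $e^{-(\lambda-\xi_*)^2}T(y_*,\lambda)$ is bounded there by $C(a,t)$. It has finite order, so the Phragmén–Lindelöf theorem gives the same bound between the lines. Setting $\xi=\xi_*$ bounds $M$, and (2.8) bounds $M^{-1}$. ∎

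*Proof of Theorem 2, on the lifespan of the solution.* Let $Q$ first be smooth, and put $\lambda=i\eta$ with $\eta\to+\infty$. Below, $o(1)$ is uniform on $\mathbb R\times[0,t]$. Its rate depends only on $a$, $t$ and the modulus of continuity of $Q$ in $x$. Lemma 1 and (3.3) give
$$
2\eta\Gamma\sigma=\mathcal Q+o(1),\qquad \eta S=\eta\sigma+\mathcal Q+o(1). \tag{3.5}
$$

Since $E_\pm$ are preserved in time, the Lax pair has a fundamental solution $(I+\Gamma)\phi\,e^{-i(\lambda x+2\lambda^2t)\sigma}$ with $\phi$ diagonal. The diagonal parts of the two equations are
$$
\phi_x=\mathcal Q\Gamma\phi,\qquad
\phi_t=(2\lambda\mathcal Q\Gamma+i\sigma\mathcal Q_x\Gamma-i\sigma\mathcal Q^2)\phi .
$$
By (3.2), the second can be written
$$
\phi_t=i\sigma\phi_{xx}-2i\sigma\mathcal Q(\mathcal Q-2\eta\Gamma\sigma)\phi .
$$

Let $\phi_{\rm av}$ be the mean of $\phi$ over $[x,x+1]$. The first equation gives $\phi_x=o(1)\phi$, so $\phi=(I+o(1))\phi_{\rm av}$ on that interval. Averaging the second equation and using (3.5) gives $\partial_t\phi_{\rm av}=o(1)\phi_{\rm av}$. Hence $\phi(x,t)=(I+o(1))\phi(x,0)$, and
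$$
M(i\eta)=e^{2it\eta^2\sigma}+o(1).
$$
This is the normalization $\mu(i\eta)\to I$.

By (3.1), $SM=MS_0$. In view of (3.5), the upper right block of this identity reads
$$
2\eta M_{12}+QM_{22}-M_{11}Q_0=o(1),
$$
which is (2.6).

For general data, the smooth approximations converge uniformly on $\mathbb R\times[0,t]$. They have a common bound $a$ and a common modulus of continuity. Their functions $\mu^{\pm1}$ and $\bar\partial\mu$ are uniformly bounded by Lemma 4, so a subsequence converges locally uniformly. The limit is bounded, has a bounded inverse and solves (2.5). Both limits in $\eta$ persist because they are uniform.

Finally, let $\tilde\mu$ be another bounded solution. Both solutions lie in $W^{1,p}_{\rm loc}$ for finite $p$, and $\bar\partial(\tilde\mu\mu^{-1})=O$. Liouville's theorem and the normalization give $\tilde\mu=\mu$. ∎

### 3.3 Time dependence of the spectral data

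We now estimate $S$ at time $t$ in terms of $Q_0$. By scaling we assume $\kappa_0=\nu$, so that $N_1(Q_0)\le\nu$. This inequality survives mollification. The main point in the self-focusing case is that the dependence on the unknown amplitude $a$ can be removed from Lemma 4.

**Lemma 5.** *If $\varepsilon=-1$, then $|M(\lambda)^{\pm1}|\le e^{C(1+t)\eta}$ for $0\le\eta\le2$.*

*Proof.* Put $u(\eta)=\sup_\xi\log|M(\xi+i\eta)|$ and $u_*=\sup_{[0,2]}u$. By Lemma 4, $u$ is bounded. By (2.8), $T$ is unitary for real $\lambda$, so $u_*\ge u(0)=0$.

*Large heights.* For $\eta\ge1$ define the holomorphic function
$$
F(y,\lambda)=T(y,\lambda)\,(I+\Gamma_0(y,\lambda))\,e^{i(\lambda(x-y)+2\lambda^2t)\sigma}.
$$
Equation (3.2) gives $F_y=-F\mathcal Q_0\Gamma_0$. Thus $\log|F|$ is Lipschitz in $y$ with constant at most $1/(4\eta)$. At $y=x+4t\xi$ the exponential factor is unitary, so there $\log|F|$ differs from $\log|M|$ by at most $\log2$.

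Fix $\lambda_*=\xi_*+i\eta$ with $\eta\ge2$, and put $y_*=x+4t\xi_*$. On the circle $|\lambda-\lambda_*|=\eta/2$ we obtain
$$
\log|F(y_*,\lambda)|\le u(\operatorname{Im}\lambda)+\log2+t .
$$
Let $\beta=16(3+t)$ and $d=\sup_{\eta\ge1}(u(\eta)-\beta\log\eta)$, which is finite. The mean of $\log(1+\frac12\sin\theta)$ equals that of $\frac12\log(1-\frac14\sin^2\theta)$, and so is at most $-1/16$. Subharmonicity of $\log|F(y_*,\cdot)|$ gives, for $\eta\ge2$,
$$
u(\eta)\le d+\beta\log\eta-\frac\beta{16}+t+2\log2\le d+\beta\log\eta-1 .
$$
The supremum $d$ is therefore approached on $[1,2]$. Hence $d\le u_*$, and
$$
u(\eta)\le u_*+\beta\log\eta\qquad(\eta\ge1). \tag{3.6}
$$

*Small heights.* Since $\operatorname{Re}U_0=\eta\sigma$, we have $|T(y_*,\lambda)|\le|M(\lambda)|e^{4t\eta|\xi-\xi_*|}$. Consider the upper half-disc of radius $6$ centred at $\xi_*$. The subharmonic function $\log|T(y_*,\cdot)|$ vanishes on the diameter. By (3.6) it is at most $u_*+\beta\log6+72t$ on the arc.

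The harmonic measure of the arc at $\xi_*+i\eta$ is $\frac4\pi\arctan\frac\eta6\le\frac\eta4$. Hence
$$
u(\eta)\le\frac\eta4\big(u_*+C(1+t)\big)\qquad(0\le\eta\le2).
$$
Taking the supremum gives $u_*\le C(1+t)$, and then the bound for $M$.

The same argument works in the lower half-plane, with the two blocks exchanged in Lemma 1. By (2.8) it gives the bound for $M^{-1}$. ∎

We also need a solution of the $\bar\partial$-equation that decays faster than the Cauchy integral. Modified kernels of this kind are familiar from [21].

**Lemma 6.** *Let $0<\delta\le1$. Let $h>0$ be bounded and integrable, with $h(\xi)\le Ch(\xi')$ for $|\xi-\xi'|\le1$. Put*
$$
H(\lambda)=\frac1\pi\int\frac{(\eta+\delta)\,h(\zeta)}{(\xi-\zeta)^2+(\eta+\delta)^2}\,d\zeta .
$$
*Then $h(\xi)\le CH(\lambda)$ for $0\le\eta\le2$. If $g$ is measurable, is supported in $0\le\eta\le\delta$ and satisfies $|g|\le Ch/\delta$, there is a continuous $\mathcal E$ on $\eta\ge0$ with $\bar\partial\mathcal E=g$ and $|\mathcal E|\le CH$.*

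*Proof.* The first claim follows by restricting the integral to $|\zeta-\xi|\le1$. For the second, take
$$
\mathcal E(\lambda)=\frac1\pi\iint g(w)\left(\frac1{\lambda-w}-\frac1{\lambda-w+2i\delta}\right)d^2w .
$$
The second fraction is holomorphic for $\eta\ge0$, and $|\lambda-w+2i\delta|\ge\max(|\lambda-w|,\delta)$.

Where $|\lambda-w|\ge\delta$, the kernel is at most $18\delta/|\lambda-\operatorname{Re}w+i\delta|^2$, and this part contributes at most $CH$. The remaining part occurs only for $\eta\le2\delta$. Its kernel is at most $2/|\lambda-w|$, so it contributes at most $Ch(\xi)\le CH$. ∎

The function $H$ is bounded and harmonic, and $\int H\,d\xi=\int h\,d\xi$ at every height.

*Proof of Theorem 1.* Let $0<\delta\le1/(1+t)$, to be chosen for each sign. We extend $S$, with a controlled error, to the domain
$$
\Omega=\{\eta>Kc(\xi)\}\cup\{\eta>0,\ Kc(\xi)<\delta/2\}.
$$
Points of $\overline\Omega$ with $\eta\ge\delta/2$ satisfy $\eta\ge Kc$. Points of $\overline\Omega$ with $\eta\le\delta$ satisfy $Kc\le\delta$. Every nonreal boundary point satisfies
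$$
Kc\ge\delta/2,\qquad\eta\le Kc . \tag{3.7}
$$

Take a smooth function $0\le\vartheta(\eta)\le1$ that vanishes for $\eta\le\delta/2$, equals one for $\eta\ge\delta$, and has $|\vartheta'|\le4/\delta$. On $\overline\Omega$ put
$$
Z=(1-\vartheta)A+\vartheta S_0,\qquad \Sigma(\lambda)=M(\lambda)\,Z(x+4t\xi,\lambda)\,M(\lambda)^{-1}.
$$
By (3.1), $\Sigma=S(x,t,\cdot)$ for $\eta\ge\delta$. By Lemma 2, $|Z|\le3$ everywhere and $|Z-\sigma|\le1/4$ for $\eta\le\delta$. Equation (2.7) gives
$$
\bar\partial\Sigma=M\Delta M^{-1},\qquad
\Delta=\tfrac i2\vartheta'(S_0-A)+2t(1-\vartheta)(A_y-[U_0,A]).
$$
The error $\Delta$ vanishes for $\eta\ge\delta$, and Lemma 2 gives
$$
|\Delta|\le Cc(\xi)/\delta^2 . \tag{3.8}
$$

We shall use the following form of the maximum principle. A subharmonic function on $\Omega$ that is bounded above, and is nonpositive at all finite boundary points, is nonpositive.

**The case $\varepsilon=-1$.** Take $\delta=1/(1+t)$ and $h=c/\delta$. Lemma 5 and (3.8) give $|\bar\partial\Sigma|\le Ch/\delta$. Apply Lemma 6 to $\bar\partial\Sigma$, extended by zero outside $\Omega$. Then $\Sigma-\mathcal E$ is holomorphic in $\Omega$. It is bounded by Lemma 4.

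At real boundary points $M$ and $A$ are unitary, so $|\Sigma|=1$. At the other boundary points, (3.7) gives $h\ge1/(2K)$ and $(1+t)\eta\le Kh$. Lemma 5 then gives $|\Sigma|\le3e^{Ch}\le e^{C'h}$.

Thus $\log|\Sigma-\mathcal E|\le CH$ on $\partial\Omega$, and hence in $\Omega$. Since $|\mathcal E|\le CH$, we obtain
$$
\log|S(x,t,\lambda)|\le CH(\lambda)\qquad(\eta\ge1),
$$
uniformly in $x$.

Because $S^2=I$, we have $(S-S^\dagger)^\dagger(S-S^\dagger)=S^\dagger S+(S^\dagger S)^{-1}-2I$. Therefore $|S-S^\dagger|=|S|-|S|^{-1}$. For $\eta\ge\max(1,2\|Q(t)\|)$ we know that $1\le|S|\le3$, so $|S-S^\sharp|\le C\log|S|\le CH$. Lemma 3 yields
$$
\kappa(Q(t))\le C(1+t). \tag{3.9}
$$

**The case $\varepsilon=+1$.** Now $J=\sigma$. Put
$$
L(t)=1+t+2\int_0^t\|Q(s)\|\,ds,\qquad\delta=\frac1{100L},\qquad h=\min(1,c/\delta).
$$
By (2.9), for $\eta\geq0$,
$$
\partial_x[\psi]=2\eta|\psi|^2,\qquad|(\partial_t-4\xi\partial_x)[\psi]|\le2\|Q\|\,\partial_x[\psi].
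$$
So $[\psi]$ is monotone in $x$ and along the curves $\dot x=-4\xi\pm2\|Q\|$. With $y=x+4t\xi$, this gives
$$
[\psi](y-L,0)\le[\psi](x,t)\le[\psi](y+L,0).
$$
For $\lambda\in\overline\Omega$ with $\eta\le\delta$, Lemma 2(c) now implies
$$
|[\psi](x,t)-[\psi](y,0)|\le8\delta Le^{6\delta L}|\psi(y,0)|^2 .
$$
Consequently $|M^\dagger\sigma M-\sigma|\le1/8$ at these points.

Fix a unit vector $v$ and put $f=v^\dagger\sigma\Sigma v$ and $w=M^{-1}v$. For $\eta\le\delta$,
$$
f=w^\dagger(M^\dagger\sigma M)Zw,\qquad\bar\partial f=w^\dagger(M^\dagger\sigma M)\Delta w .
$$
Hence $\operatorname{Re}f\ge|w|^2/2$. Since $c\le\delta$ at these points, (3.8) gives $|\bar\partial f/f|\le Ch/\delta$.

For $\eta\ge\delta$, split $v=v_-+v_+$ along $E_\mp$. Then $\operatorname{Re}f=[v_-]-[v_+]>0$, because $[\psi]$ is strictly increasing in $x$ for every nonzero solution. Thus $\log f$ is well defined on $\overline\Omega$, and $|\arg f|<\pi/2$.

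At real boundary points $f=w^\dagger\sigma Aw$ is real. At the other boundary points $h\ge1/(2K)$. So $|\arg f|\le CH$ on $\partial\Omega$. Apply Lemma 6 to $\bar\partial\log f$, and then the maximum principle to $\pm\operatorname{Im}(\log f-\mathcal E)$. This gives $|\arg f|\le CH$ throughout $\Omega$.

For $\eta\ge\max(1,2\|Q(t)\|)$ we have $|f|\le3$, so $|S-S^\sharp|=2\sup_v|\operatorname{Im}f|\le CH$. Lemma 3 yields
$$
\kappa(Q(t))\le C\Big(1+\int\min(1,Lc)\,d\xi\Big),\qquad L'\le1+2\kappa(Q(t)). \tag{3.10}
$$
The integral is at most $L$. Gronwall's inequality therefore gives $\kappa(Q(t))\le Ce^{Ct}$.

For $C_b^k$ data, rescale so that the last part of Lemma 2 applies. The integral in (3.10) is then at most $CL^{1/k}$. Hence $L\le C(1+t)^{k/(k-1)}$ and $\kappa(Q(t))\le C(1+t)^{1/(k-1)}$, with constants depending on $k$.

**Passage to general data.** By (2.4), these estimates bound $N_1$ on bounded time intervals, so smooth solutions are global. The bounds are uniform under mollification of $Q_0$. By the local theory, the corresponding solutions converge in $C([0,t];\mathcal X)$ for every $t$. The limit obeys the same bounds, and the Lipschitz dependence follows from them. Undoing the scaling proves Theorem 1. Theorem 2 then holds for all times. ∎

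### 3.4 Soliton solutions

We now prove Theorem 3. It suffices to treat a scalar field $q$, placed in one entry of $Q$. It is known that the amplitudes of solitons add at a synchronized collision [22, 23]. We must arrange that $N$ solitons collide after a time of order $N$, starting from data bounded independently of $N$.

We recall the dressing construction [24]. Take distinct points $\lambda_j=\xi_j+i\eta_j$, $1\le j\le N$, with $\eta_j>0$, and a real number $\tau$. Put
$$
b_j(\lambda)=\frac{\lambda-\lambda_j}{\lambda-\bar\lambda_j},\qquad w_j=e^{2i\lambda_jx+4i\lambda_j^2(t-\tau)}.
$$
There is a unique product $B(\lambda)$ of factors $I+(b_j-1)P_j$, with rank-one orthogonal projections $P_j$, such that
$$
B(\lambda_j)\binom1{w_j}=0\qquad(1\le j\le N). \tag{3.11}
$$
The product does not depend on the order in which the factors are constructed. The function
$$
q_\tau=2i\lim_{\lambda\to\infty}\lambda B_{12}=4\sum_j\eta_j(P_j)_{12}
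$$
is a smooth solution of the self-focusing equation, and $Be^{-i(\lambda x+2\lambda^2t)\sigma}$ solves its Lax pair. At $(x,t)=(0,\tau)$ every $P_j$ projects onto $(1,1)^{\mathsf T}$. Hence $q_\tau(0,\tau)=2\sum_j\eta_j$.

**Lemma 7.** *For each $\tau\ge1$ the parameters can be chosen so that $q_\tau(0,\tau)\ge2\tau$ and $\|\partial_x^nq_\tau(\cdot,0)\|\le C_n$ for all $n\ge0$, with $C_n$ independent of $\tau$.*

*Proof.* *Choice of amplitudes.* Let $N=\lceil\tau\rceil$, and let $\eta_j$ be $1$ plus the fractional part of $j\sqrt2$. Then $q_\tau(0,\tau)\ge2\tau$. Since $|2n^2-p^2|\ge1$ for integers $n\ne0$ and $p$, we have $|\eta_j-\eta_k|\ge1/(4|j-k|)$.

For $j\ne k$ put $a_{jk}=-\log|b_k(\lambda_j)|$. Whatever the $\xi_j$ are,
$$
0<a_{jk}\le\log\frac4{|\eta_j-\eta_k|}.
$$
The numbers $\eta_k$ with $|k-j|\le n$ are $1/(8n)$-separated. Ordering them on each side of $\eta_j$ gives
$$
\sum_{0<|k-j|\le n}a_{jk}\le2\sum_{r=1}^{2n}\log\frac{32n}r\le4n\log(16e)\le16n . \tag{3.12}
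$$

*Choice of velocities.* We require
$$
8\eta_j\tau\,\xi_j=80\eta_jj+\sum_{k>j}a_{jk}-\sum_{k<j}a_{jk}. \tag{3.13}
$$
The right side is continuous in $(\xi_1,\dots,\xi_N)$. After division by $8\eta_j\tau$ it is at most $24$ in modulus, by (3.12) and $N\le2\tau$. Brouwer's theorem gives a solution with all $|\xi_j|\le24$.

*Bounds at $t=0$.* Fix $x$, and let $j_0$ be an integer nearest to $x/40$. Put $n_j=|j-j_0|$. Write $B=B_*\tilde B$, where $B_*$ is the factor with index $j_0$, or $I$ if there is none. Define
$$
\beta_1=\prod_{k<j_0}b_k,\qquad\beta_2=\prod_{k>j_0}b_k,\qquad X=\tilde B\operatorname{diag}(\beta_1,\beta_2)^{-1}.
$$
Then $X$ is rational, $X(\infty)=I$, $\det X=1$ and $X(\bar\lambda)^\dagger X(\lambda)=I$.

In the upper half-plane, the first column of $X$ has at most simple poles, at the $\lambda_j$ with $j<j_0$. The second column has them at the $\lambda_j$ with $j>j_0$. By the symmetry, each such pole gives a pole of the other column at $\bar\lambda_j$, with a residue of the same length $r_j$.

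Condition (3.11) says that the residue at $\lambda_j$ is $\Pi_j$ times the value there of the other column, where
$$
\Pi_j=-\frac{w_j\beta_2(\lambda_j)}{\beta_1'(\lambda_j)}\quad(j<j_0),\qquad
\Pi_j=-\frac{\beta_1(\lambda_j)}{w_j\beta_2'(\lambda_j)}\quad(j>j_0).
$$
Since $\log|w_j|=-2\eta_jx+8\eta_j\tau\xi_j$, equation (3.13) gives, for $j<j_0$,
$$
\log\frac{|\Pi_j|}{2\eta_j}=-2\eta_j|x-40j|+\sum_{j<k\le j_0}a_{jk}+\sum_{j<k<j_0}a_{jk}.
$$
For $j>j_0$ the same formula holds with the ranges $j_0\le k<j$ and $j_0<k<j$. As $|x-40j|\ge20n_j$, estimate (3.12) gives $|\Pi_j|\le4e^{-8n_j}$. In particular $\sum_jn_j^2|\Pi_j|\le1/16$.

For distinct $j,k\ne j_0$ we have $|\lambda_j-\lambda_k|\ge1/(8n_jn_k)$, and always $|\lambda_j-\bar\lambda_k|\ge2$. Put $\varrho=\sum_kn_kr_k$. The partial fraction expansion of $X$ gives
$$
r_j\le|\Pi_j|(1+8n_j\varrho).
$$
Hence $\varrho\le(1+8\varrho)/16$, that is, $\varrho\le1/8$.

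On $|\lambda|\ge28$ it follows that $|X-I|\le1/2$, and also $|B_*^{\pm1}|\le3$. So
$$
B\sigma B^{-1}=B_*X\sigma X^{-1}B_*^{-1}=\sigma+\sum_{k\ge1}S_k\lambda^{-k}
$$
is bounded there by an absolute constant. Thus $|S_k|\le C\,28^k$ for all $x$ and $\tau$.

The equation $(B\sigma B^{-1})_x=[U,B\sigma B^{-1}]$ gives
$$
S_1=i\mathcal Q,\qquad\partial_xS_k=-i[\sigma,S_{k+1}]-i[S_1,S_k].
$$
By induction, every derivative of every $S_k$ is bounded independently of $x$ and $\tau$. ∎

*Proof of Theorem 3.* We place these profiles on disjoint intervals, a device used for a different purpose in [25]. Let $(\tau_n)$ be a sequence of rationals in $[1,\infty)$ that contains each such rational infinitely often. With $\chi$ as in Lemma 2, put
$$
q(x,0)=\sum_{n\ge1}\chi\Big(\frac{x-3n^2}n\Big)\,q_{\tau_n}(x-3n^2,0).
$$
The supports are disjoint, so this datum lies in $C_b^\infty$ by Lemma 7. Theorem 1 gives a global smooth solution $q$.

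Fix a rational $\tau\ge1$ and consider the translates $q(x+3n^2,t)$ with $\tau_n=\tau$. By the Arzelà–Ascoli theorem, a subsequence converges locally, with all derivatives, to a smooth solution. Its initial value is $q_\tau(\cdot,0)$, so by uniqueness it equals $q_\tau$. Therefore
$$
\|q(\tau)\|\ge q_\tau(0,\tau)\ge2\tau .
$$
Since $\|q(t)\|$ is continuous in $t$, the inequality holds for all real $\tau\ge1$. ∎

## 4. Concluding Remarks

The initial value problem studied in [4] can be solved rigorously for any matrix size and without boundary conditions. The Gel'fand–Levitan–Marchenko equations are replaced by the linear equation (2.5). It is uniquely solvable for every datum in $M^{\infty,1}$, with no assumption on eigenvalues or spectral singularities. In the self-focusing case the amplitude grows at most linearly, and Theorem 3 shows that this order cannot be lowered, even for $C_b^\infty$ data.

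We do not claim that the self-defocusing rates are optimal. For that sign and $m=l=1$, the existence statement is the theorem of Klaus [12]. We do not know whether every self-defocusing solution with $C_b^\infty$ data stays bounded. Systems with nonlinearities of mixed sign are also not covered, because Section 3.3 uses the positivity of either $J$ or $J\sigma$.

## References

1. V. E. Zakharov and A. B. Shabat, Sov. Phys. JETP **34** (1972) 62; **37** (1973) 823.
2. S. V. Manakov, Sov. Phys. JETP **38** (1974) 248.
3. T. Tsuchida and M. Wadati, J. Phys. Soc. Jpn. **67** (1998) 1175.
4. J. Ieda, M. Uchiyama and M. Wadati, J. Math. Phys. **48** (2007) 013507; arXiv:nlin/0603010.
5. B. Prinari, F. Demontis, S. Li and T. P. Horikis, Physica D **368** (2018) 22.
6. B. Prinari, M. J. Ablowitz and G. Biondini, J. Math. Phys. **47** (2006) 063508.
7. D. Kraus, G. Biondini and G. Kovačič, Nonlinearity **28** (2015) 3101.
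8. G. Biondini, D. Kraus and B. Prinari, Commun. Math. Phys. **348** (2016) 475.
9. H. Liu, J. Shen and X. Geng, Lett. Math. Phys. **113** (2023) 23.
10. B. Dodson, A. Soffer and T. Spencer, arXiv:2003.08849.
11. S. Kotani, Y. Wang, J. Xu and S. Zhang, *Global flows for the cubic nonlinear Schrödinger equation without decay assumptions*, arXiv:2609.23324.
12. F. Klaus, *Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\mathbb R)$*, arXiv:2609.29147.
13. A. G. Athanassoulis, arXiv:2611.34274.
14. A. L. Sakhnovich, L. A. Sakhnovich and I. Ya. Roitberg, *Inverse Problems and Nonlinear Evolution Equations* (de Gruyter, 2013).
15. B. Harrop-Griffiths, R. Killip and M. Vişan, Forum Math. Pi **12** (2024) e6.
16. T. Oh and Y. Wang, J. Differential Equations **269** (2020) 612.
17. R. Beals and R. R. Coifman, Physica D **18** (1986) 242.
18. K. T.-R. McLaughlin and P. D. Miller, Int. Math. Res. Pap. (2006) 48673.
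19. K. Gröchenig, *Foundations of Time-Frequency Analysis* (Birkhäuser, 2001), Chaps. 11–12.
20. Á. Bényi and K. A. Okoudjou, Bull. London Math. Soc. **41** (2009) 549.
21. P. W. Jones, Acta Math. **150** (1983) 137.
22. Y.-H. Sun, Phys. Rev. E **93** (2016) 052222.
23. M. Girotti, T. Grava, R. Jenkins, G. Mazzuca, K. McLaughlin and M. Yattselev, arXiv:2507.01253.
24. L. D. Faddeev and L. A. Takhtajan, *Hamiltonian Methods in the Theory of Solitons* (Springer, 1987), Part I, Chap. II.
25. S. Zhang, arXiv:2612.10534.
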